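\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\Cs}{C$^\ast$}
\newcommand{\IC}{\mathbb C}\newcommand{\IF}{\mathbb F}\newcommand{\IK}{\mathbb K}
\newcommand{\IN}{\mathbb N}\newcommand{\IQ}{\mathbb Q}\newcommand{\IZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\KK}{\mathrm{KK}}\newcommand{\K}{\mathrm K}\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\id}{\mathrm{id}}\newcommand{\ev}{\mathrm{ev}}\newcommand{\LC}{\mathrm{LC}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\Ad}{Ad}
\title[Amenable actions have simple models]{Amenable actions have simple models with the same traces}
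\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that every amenable action of a countable group on a unital separable nuclear \Cs-algebra can be replaced by one on a unital simple nuclear $\cZ$-stable \Cs-algebra without changing its equivariant KK-class, its unit, its trace simplex, or the pairing between them.
For groups with the Haagerup property, the KK-class can further be replaced by any class that maps unitally to it.
As applications, we determine which Kirchberg algebras are crossed products of unital simple AF-algebras by free groups, and we show that every unital Kirchberg algebra is a full amalgamated free product of unital simple stably finite \Cs-algebras.
The latter answers a question of Suzuki.
\end{abstract}
\maketitle

\section{Introduction}
Amenability of actions on \Cs-algebras goes back to Anantharaman-Delaroche \cite{AD}.
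Suzuki \cite{Suzeq} found that non-amenable groups have amenable actions on simple \Cs-algebras, and Gabe and Szab\'o \cite{GS} classified the amenable outer actions on Kirchberg algebras by equivariant KK-theory.
In that setting the range of the invariant is also known.
By a construction due to Pimsner, Kumjian, Meyer and Ozawa--Suzuki, every amenable action on a separable nuclear \Cs-algebra is equivariantly KK-equivalent to one on a Kirchberg algebra (see Theorem D of \cite{GS}).
This construction destroys all traces.

For unital stably finite algebras, Gardella \cite{Gar} recently classified the amenable strongly outer actions of groups with the Haagerup property, assuming the UCT.
Much less is known about existence.
Non-unital stably finite examples were given in \cite{Suzsf}, but the first unital example for a non-amenable group appeared only in \cite{Suz}, where free groups are shown to act amenably on unital simple AF-algebras.
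Those actions come from a Baire category argument in a space of subshifts from \cite{FSZ}, and neither their K-theory nor their traces are prescribed.
In this paper we give a construction that keeps both, and that works for every group.

Let $\Gamma$ be a countable discrete group.
A \emph{$\Gamma$-algebra} is a separable \Cs-algebra with an action of $\Gamma$; it is \emph{amenable} if the action is.
For unital $\Gamma$-algebras $A$ and $B$, a class in $\KK^\Gamma(A,B)$ is \emph{unital} if it carries the class of the unital map $\IC\to A$ to that of $\IC\to B$.
We call a unital $\Gamma$-algebra $A$ \emph{standard} if it is simple and nuclear, the action is amenable, outer and strongly outer, and $A\cong A\otimes\cZ$ equivariantly for the trivial action on the Jiang--Su algebra $\cZ$.
Write $T(A)$ for the space of tracial states.
A standard $\Gamma$-algebra is stably finite if $T(A)\neq\emptyset$, and is a Kirchberg algebra otherwise.

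\begin{Thm}\label{Thm:model}
Let $F$ be a unital nuclear amenable $\Gamma$-algebra.
Then there are a standard $\Gamma$-algebra $A$, a unital invertible class $z\in\KK^\Gamma(A,F)$, and an equivariant affine homeomorphism $T(F)\to T(A)$, $\tau\mapsto\hat\tau$, such that $\hat\tau=\tau\circ z_*$ on $\K_0(A)$.
\end{Thm}

Thus simplicity places no restriction on these invariants.
We do not assume the UCT, the algebra $F$ may have purely infinite quotients, and its traces need not be faithful.
A version for non-amenable actions is given in Remark \ref{Rem:E}.
The existence theorem of \cite{Suz} is already contained in the following special case, since every exact group acts amenably on a totally disconnected compact metrizable space.

\begin{Cor}\label{Cor:Bauer}
Let $\Gamma$ act amenably on a compact metrizable space $X$.
Then there is a standard $\Gamma$-algebra $A$ with $T(A)\cong\Prob(X)$ equivariantly.
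If $X$ is totally disconnected, $A$ can be taken to be an AF-algebra.
\end{Cor}
\begin{proof}
Apply Theorem \ref{Thm:model} to $C(X)\otimes\cQ$, where $\cQ$ is the universal UHF-algebra.
For totally disconnected $X$, the result is AF by Section \ref{sub:AF}.
\end{proof}

For the groups treated in \cite{Gar}, the KK-class and the traces can be taken from two different algebras.

\begin{Thm}\label{Thm:range}
Assume that $\Gamma$ has the Haagerup property.
Let $D$ and $F$ be unital nuclear $\Gamma$-algebras with $F$ amenable, and let $x\in\KK^\Gamma(D,F)$ be unital.
Then there are a standard $\Gamma$-algebra $A$, a unital invertible class $z\in\KK^\Gamma(A,D)$, and an equivariant affine homeomorphism $T(F)\to T(A)$, $\tau\mapsto\hat\tau$, such that $\hat\tau=\tau\circ x_*\circ z_*$ on $\K_0(A)$.
\end{Thm}

The crossed products of the actions in \cite{Suz} are Kirchberg algebras.
With Theorem \ref{Thm:range} we determine exactly which Kirchberg algebras arise from free groups acting on simple AF-algebras.

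\begin{Thm}\label{Thm:AF}
Let $2\le n<\infty$ and let $B$ be a unital Kirchberg algebra. The following are equivalent.
\begin{enumerate}[\upshape(1)]
\item $B\cong A\rtimes_{\mathrm r}\IF_n$ for an action of $\IF_n$ on a unital simple AF-algebra $A$.
\item The same holds with $A$ standard.
\item $B$ satisfies the UCT, $\K_1(B)$ is torsion-free, and there are a group $\IZ\subset U\subset\IQ$ and homomorphisms
\[\epsilon\colon U\to\K_0(B),\qquad v\colon U^n\to\K_1(B),\qquad\theta\colon\K_1(B)\to\K_0(B)^n\]
such that $\epsilon(1)=[1_B]$, $v$ is injective with torsion-free cokernel, and $\theta\circ v=\epsilon^{\oplus n}$.
\end{enumerate}
When $\K_1(B)$ is finitely generated, {\upshape(3)} says that $B$ satisfies the UCT and $\K_1(B)$ is free of rank at least $n$.
\end{Thm}

Suzuki \cite{Suz} observed that his crossed products are full amalgamated free products of unital simple stably finite \Cs-algebras, and asked which unital Kirchberg algebras have this form.
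Theorem \ref{Thm:AF} excludes, for instance, all Cuntz algebras from his construction.
Nevertheless, the answer is that all of them do, with or without the UCT.

\begin{Cor}\label{Cor:amal}
Every unital Kirchberg algebra $B$ is isomorphic to a full amalgamated free product $A_0\ast_D A_1$, where $D\subset A_0,A_1$ are unital inclusions of unital simple separable nuclear $\cZ$-stable stably finite \Cs-algebras.
\end{Cor}
\begin{proof}
Let $\Gamma=\IZ/2\IZ\ast\IZ/3\IZ$.
It acts amenably on its Gromov compactification $\overline\Gamma=\Gamma\cup\partial\Gamma$ (Section 5.3 of \cite{BO}), and $C(\partial\Gamma)\rtimes\Gamma\cong\cO_2$ by \cite{Spi}.
Put
\[F:=C(\partial\Gamma)\oplus\bigl(C(\overline\Gamma)\otimes B\bigr),\]
with the trivial action on $B$.
As $C(\overline\Gamma)\rtimes\Gamma$ is an extension of $\cO_2$ by $\IK(\ell^2\Gamma)$, the map $b\mapsto(0,\delta_1\otimes b)$ is a KK-equivalence $B\to F\rtimes\Gamma$.
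The projection $(1,\delta_1\otimes1_B)\in F$ has value $1$ under every tracial state, and its class in $\K_0(F\rtimes\Gamma)\cong\K_0(B)$ is $[1_B]$.

Take $A$ as in Theorem \ref{Thm:model}.
By strict comparison \cite{Ror}, the corresponding element of $\K_0(A)$ is the class of a non-zero projection $p\in M_k(A)$.
The algebra $A\rtimes\Gamma$ is a Kirchberg algebra (Section \ref{sub:ame}) and is KK-equivalent to $F\rtimes\Gamma$ by descent.
Hence $pM_k(A\rtimes\Gamma)p\cong B$ by the Kirchberg--Phillips theorem \cite{Phi}.
Put
\[D:=pM_k(A)p,\quad A_0:=pM_k(A\rtimes\IZ/2\IZ)p,\quad A_1:=pM_k(A\rtimes\IZ/3\IZ)p.\]
These algebras are simple by \cite{Kis}, nuclear and $\cZ$-stable, and they are stably finite because they embed in matrix algebras over $A$.
The algebra $A\rtimes\Gamma$ is the full free product of $A\rtimes\IZ/2\IZ$ and $A\rtimes\IZ/3\IZ$ over $A$.
Since $p$ is full in $M_k(A)$, this decomposition passes to the corner.
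Indeed, Morita equivalence identifies the pairs of representations of the two factors that agree on $A$ with the pairs of representations of $A_0,A_1$ that agree on $D$.
\end{proof}

The proof of Theorem \ref{Thm:model} follows the familiar plan of making an inductive limit simple by adding point evaluations of small trace, as in \cite{Goo, JS}.
Dadarlat \cite{Dad03} used this plan, together with Voiculescu's quasidiagonality of cones \cite{Voi}, to reduce the UCT problem to simple tracially AF algebras.
Here neither finite-dimensional representations nor invariant states are available.
We therefore first take the join of $F$ with a KK-contractible traceless algebra.
This changes neither the KK-class nor the traces, but afterwards the identity map can be deformed equivariantly into a full map, at the cost of an auxiliary tensor factor.
The cone over that factor is then placed, approximately, on a Rokhlin tower of small trace; for this use of cones compare \cite{SWW}.
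The resulting connecting maps are only approximately multiplicative and approximately equivariant, so we use the generalized inductive limits of \cite{BK}.
We compute the KK-class of the limit by a telescope argument in the spirit of \cite{Dad94}.

We do not describe the whole range of the invariant in \cite{Gar}, since Theorem \ref{Thm:range} starts from an algebra $F$ that already carries the desired traces.

\section{Preliminaries}
\subsection*{Conventions}
The action of $g\in\Gamma$ is written $a\mapsto g\cdot a$.
Tensor products are minimal and carry the diagonal action, and $\cO_2$, $\cO_\infty$, $\cQ$, $\cZ$ carry the trivial action.
Homotopies are point-norm continuous paths of unital equivariant $*$-homomorphisms.
An \emph{equivalence} is an equivariant $*$-homomorphism that is invertible in $\KK^\Gamma$.
Kasparov products are written as compositions.
An action is \emph{strongly outer} if, for each $g\ne1$ and each $g$-invariant tracial state $\tau$, the automorphism induced by $g$ on the weak closure of the GNS representation of $\tau$ is outer.
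We include $0$ in $\IN$.

\subsection{Amenable actions}\label{sub:ame}
For a unital $\Gamma$-algebra $P$, regard $C_c(\Gamma,P)$ as a subspace of the Hilbert module $\ell^2(\Gamma,P)$, with $(g\cdot\xi)(k)=g\cdot\xi(g^{-1}k)$.
By \cite{OS}, $P$ is amenable if and only if there are $\xi_n\in C_c(\Gamma,P)$ with $\|\xi_n\|\le1$ and
\begin{equation}\label{eq:QAP}
\|\langle\xi_n,\xi_n\rangle-1\|\to0,\qquad\|g\cdot\xi_n-\xi_n\|\to0,\qquad\|a\xi_n-\xi_na\|\to0
\end{equation}
for all $g\in\Gamma$ and $a\in P$.
Amenability passes to ideals, quotients, extensions, and tensor products with arbitrary $\Gamma$-algebras.

If a unital amenable $\Gamma$-algebra exists, then $\Gamma$ is exact (Corollary 3.6 of \cite{OS}), so it acts amenably on some compact metrizable space.
We then write $X_\Gamma$ for the space of probability measures on that space.
It is a compact convex $\Gamma$-space, and it is amenable, as one sees by integrating the maps that witness amenability.

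If $\Gamma$ is non-amenable and $A$ is standard, then $A\rtimes\Gamma=A\rtimes_{\mathrm r}\Gamma$ is a Kirchberg algebra.
Indeed, it is nuclear by \cite{AD}, simple by \cite{Kis}, and $\cZ$-stable.
It has no tracial state, because \eqref{eq:QAP} and an invariant state on $A$ would make $\Gamma$ amenable.
So it is purely infinite by \cite{Ror}.

\subsection{Extensions in equivariant KK-theory}
An extension with an equivariant completely positive contractive (c.p.c.) section gives an exact triangle in $\KK^\Gamma$; see \cite{MN}.
Amenability supplies such a section after stabilization.

\begin{Lem}\label{Lem:ext}
Let $0\to I\to E\to Q\to0$ be an extension of $\Gamma$-algebras, with $Q$ unital, nuclear and amenable.
If $I$ is $\KK^\Gamma$-contractible, then $E\to Q$ is an equivalence.
\end{Lem}
\begin{proof}
Let $\IK=\IK(\ell^2\Gamma)$, with $s\cdot e_{g,h}=e_{sg,sh}$.
Tensoring with $\IK$ is naturally isomorphic to the identity of $\KK^\Gamma$, so it suffices to find an equivariant c.p.c.\ section of $E\otimes\IK\to Q\otimes\IK$.

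Choose a c.p.c.\ section $\sigma\colon Q\to E$ by the Choi--Effros theorem, and put $\sigma_k(q)=k\cdot\sigma(k^{-1}\cdot q)$.
Take $\xi_n$ as in \eqref{eq:QAP} for $Q$, and lift it to $\eta_n\in C_c(\Gamma,E)$ of norm at most one.
The formula
\[S_n(q\otimes e_{g,h})=\sum_{k\in\Gamma}(g\cdot\eta_n)(k)^*\,\sigma_k(q)\,(h\cdot\eta_n)(k)\otimes e_{g,h}\]
defines an equivariant c.p.c.\ map, being a compression of $\bigoplus_k\sigma_k\otimes\id$.
Modulo $I\otimes\IK$ this element equals $\langle g\cdot\xi_n,q(h\cdot\xi_n)\rangle\otimes e_{g,h}$, which tends to $q\otimes e_{g,h}$.

It remains to see that the maps with an equivariant c.p.c.\ lift form a point-norm closed set.
Let $(e_m)$ be an approximate unit of $I$ that is quasicentral in $E$ and asymptotically invariant (Lemma 1.4 of \cite{Kas}).
The multipliers $\hat e_m=\sum_g(g\cdot e_m)\otimes e_{g,g}$ are exactly invariant.
They multiply $E\otimes\IK$ into $I\otimes\IK$, asymptotically commute with $E\otimes\IK$, and act as an approximate unit on $I\otimes\IK$.
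Arveson's closure argument (\cite{Arv}; see Appendix C of \cite{BO}) only forms maps
$\hat e_m^{1/2}S\hat e_m^{1/2}+(1-\hat e_m)^{1/2}S'(1-\hat e_m)^{1/2}$
from lifts $S,S'$ and takes limits.
It therefore preserves equivariance.
\end{proof}

\subsection{Joins}
The \emph{join} of unital nuclear $\Gamma$-algebras $P$ and $V$ is
\[P\star V:=\{f\in C([0,1],P\otimes V):f(0)\in P\otimes1,\ f(1)\in1\otimes V\}.\]
It is nuclear, and it is amenable if $P$ and $V$ are.
We say that $V$ has \emph{trivial half-flip} if the maps $v\mapsto v\otimes1$ and $v\mapsto1\otimes v$ into $V\otimes V$ are homotopic.
We call $P$ \emph{flexible} if, for some unital nuclear $\Gamma$-algebra $V$, the maps $p\mapsto p\otimes1\otimes1$ and $p\mapsto1\otimes p\otimes1$ into $P\otimes P\otimes V$ are homotopic.
Both properties pass to finite tensor products.

\begin{Lem}\label{Lem:join}
\begin{enumerate}[\upshape(1)]
\item If $T(V)=\emptyset$, then $\ev_0$ identifies $T(P)$ with $T(P\star V)$.
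\item If $V$ is $\KK^\Gamma$-contractible, then $\ev_0\colon P\star V\to P$ is an equivalence. If $\IC\to V$ is an equivalence, then so is $\IC\to P\star V$.
\item If $V$ has trivial half-flip, then $P\star V$ is flexible.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) The kernel of $\ev_0$ is an extension of $V$ by $C_0((0,1),P\otimes V)$, and neither has a non-zero bounded trace.

(2) The kernels of $\ev_0$ and $\ev_1$ are the mapping cones of $V\to P\otimes V$ and $P\to P\otimes V$, respectively.
Both evaluations have equivariant c.p.c.\ sections.

(3) Put $Q=P\star V$, and let $\sigma_t\colon V\to V\otimes V$ be a homotopy from the first to the second factor embedding.
The algebra $Q\otimes V$ consists of the paths in $P\otimes V\otimes V$ that start in $P\otimes1\otimes V$ and end in $1\otimes V\otimes V$.
Follow the homotopy $f\mapsto(\id\otimes\sigma_t)\circ f$ by the homotopy
\[f\mapsto\bigl[s\mapsto(\id\otimes\sigma_1)(f(\max\{s,t\}))\bigr].\]
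This connects $\id\otimes1$ with $1\otimes\ev_1$, as maps $Q\to Q\otimes V$.
Hence both $q\mapsto q\otimes1\otimes1$ and $q\mapsto1\otimes q\otimes1$ are homotopic to $q\mapsto1\otimes1\otimes\ev_1(q)$.
\end{proof}

Let $H=(\IC\oplus\ell^2\Gamma)\otimes L^2[0,1]$, where $\Gamma$ acts by the regular representation on $\ell^2\Gamma$ and trivially elsewhere.
Let $\cO$ be the universal unital \Cs-algebra generated by a linear map $\ell\colon H\to\cO$ with $\ell(\xi)^*\ell(\eta)=\langle\xi,\eta\rangle$, and put $g\cdot\ell(\xi)=\ell(g\xi)$.
Then $\cO\cong\cO_\infty$ as a \Cs-algebra, and $\IC\to\cO$ is an equivalence by the equivariant form of Pimsner's theorem (Theorem 4.4 and Remark 4.10 of \cite{Pim}).

\begin{Lem}\label{Lem:flip}
The $\Gamma$-algebras $\cO_2$, $C(X_\Gamma)$ and $\cO$ have trivial half-flip.
\end{Lem}
\begin{proof}
Unital maps $\cO_2\to\cO_2\otimes\cO_2$ are parametrized by the unitary group of $\cO_2\otimes\cO_2$, which is connected.
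For $C(X_\Gamma)$, use convexity.

Unital equivariant maps $\cO\to\cO\otimes\cO$ correspond to equivariant linear maps $s\colon H\to\cO\otimes\cO$ with $s(\xi)^*s(\eta)=\langle\xi,\eta\rangle$.
If two of them satisfy $s(\xi)^*s'(\eta)=0$ for all $\xi,\eta$, then $(\cos t)s+(\sin t)s'$ joins them.
Rescaling $[0,1]$ onto $[0,1/2]$ gives a strongly continuous path of equivariant isometries of $H$ from the identity to an isometry $v$ whose range is orthogonal to an invariant unit vector $\zeta$.
Put $\ell'=\ell\circ v$ and $w=\ell(\zeta)$.
Then $\ell'$ is homotopic to $\ell$, and consecutive terms of
\[\ell'\otimes1,\qquad w\otimes\ell',\qquad\ell'\otimes w,\qquad1\otimes\ell'\]
are orthogonal in the above sense.
\end{proof}

\subsection{Recognizing AF-algebras}\label{sub:AF}
Let $A$ be a unital simple separable nuclear $\cZ$-stable \Cs-algebra satisfying the UCT, with $T(A)\ne\emptyset$.
Suppose that $\K_1(A)=0$, and that $\K_0(A)$ is torsion-free and has dense image in the continuous affine functions on $T(A)$.
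By \cite{EHS}, $\K_0(A)$ with the strict order is a simple dimension group with state space $T(A)$.
So $A$ has the same K-theory, unit, traces and pairing as a unital simple AF-algebra.
By the classification theorem (Theorem A of \cite{CGS}), $A$ is AF.

\section{Proof of Theorem \ref{Thm:model}}
Let $M=\bigotimes_{\Gamma\times\IN}M_2$, with the shift action on the $\Gamma$-coordinate, and let $\tau_M$ be its trace.
Put
\[R:=M\star\cO.\]
By Lemmas \ref{Lem:join} and \ref{Lem:flip}, $R$ is flexible, $\IC\to R$ is an equivalence, and $\tau_R=\tau_M\circ\ev_0$ is the only tracial state of $R$.
We first construct Rokhlin towers in $R$ that have small trace but survive in every quotient.
For $e\in M_k$, write $\tilde e\in C_0((0,1],M_k)$ for the function $t\mapsto te$.

\begin{Lem}\label{Lem:tower}
Let $K\subset\Gamma$ be a finite set containing $1$, let $k\ge1$, and let $\delta>0$.
There are a $*$-homomorphism $\pi\colon C_0((0,1],M_k)\to R$ and a projection $q\in M$ with $\tau_M(q)<\delta$ such that the following hold.
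\begin{enumerate}[\upshape(1)]
\item The algebras $g\cdot\operatorname{im}\pi$, $g\in K$, are mutually orthogonal, and $\ev_0$ maps them into $qMq$.
\item For each non-zero projection $e\in M_k$, the element $\pi(\tilde e)$ has norm one in every non-zero quotient of $R$, and $\tau_R(\pi(\tilde e)^2)>0$.
\end{enumerate}
\end{Lem}
\begin{proof}
Consider the projection of $M$ that has $e_{11}$ at the site $(1,0)$ and $e_{22}$ at the sites $(h,0)$ with $1\ne h\in K^{-1}K$.
Its $K$-translates are mutually orthogonal.
Take a non-zero subprojection $p$ with $\tau_M(p)<\delta/|K|$, and put $q=\sum_{g\in K}g\cdot p$.
Write $p=p_0+p_1$ with non-zero projections $p_0,p_1$, and choose a non-zero $*$-homomorphism $\varphi_0\colon M_k\to p_0Mp_0$.
For orthonormal vectors $f_1,\dots,f_k\in L^2[0,1]$, define $\varphi_1\colon M_k\to\cO$ by
$\varphi_1(e_{ij})=\ell(\delta_1\otimes f_i)\ell(\delta_1\otimes f_j)^*$.
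The translates of $\operatorname{im}\varphi_1$ are mutually orthogonal.

Choose continuous functions $a,b,c\colon[0,1]\to[0,1]$ such that
\begin{itemize}
\item $a=1$ on $[0,1/4]$ and $a=0$ on $[1/2,1]$;
\item $b(0)=0$ and $b=1$ on $[1/4,1]$;
\item $c=0$ on $[0,1/2]$ and $c(1)=1$.
\end{itemize}
With $f(0)=0$, put
\[\pi(f)(t)=\varphi_0(f(a(t)))\otimes1+p_1\otimes\varphi_1(f(b(t)))+(1-p_1)\otimes\varphi_1(f(c(t))).\]
For each $t$ the non-zero summands are orthogonal, so $\pi$ is a $*$-homomorphism, and it takes values in $R$.
The element $\pi(f)(t)$ lies in $pMp\otimes\cO$ for $t\le1/2$, and in $M\otimes\operatorname{im}\varphi_1$ for $t\ge1/2$.
This gives (1).

For every $t$ we have $a(t)=1$ or $b(t)=1$, so $\|\pi(\tilde e)(t)\|=1$.
Every irreducible representation of $R$ factors through one of the simple fibres $M$, $M\otimes\cO$, $\cO$.
Also $\pi(\tilde e)(0)=\varphi_0(e)$.
This gives (2).
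\end{proof}

Let $P$ be a unital $\Gamma$-algebra, and let $\cK\subset P$, $S\subset\Gamma$ and $\ve>0$.
A unital completely positive (u.c.p.) map $\Psi$ from $P$ to a unital $\Gamma$-algebra is a \emph{$(\cK,S,\ve)$-morphism} if
\[\|\Psi(ab)-\Psi(a)\Psi(b)\|\le\ve,\qquad\|\Psi(s\cdot a)-s\cdot\Psi(a)\|\le\ve\qquad(a,b\in\cK,\ s\in S).\]
The next lemma is the main step of the proof.

\begin{Lem}\label{Lem:key}
Let $P$ be a flexible unital nuclear $\Gamma$-algebra.
Let $\cK\subset P$ be compact, $S\subset\Gamma$ finite, and $\ve>0$.
Let $\cG\subset P$ be a finite set of positive elements of norm greater than $1/2$.
Then there is a point-norm continuous family $(\Phi^\lambda)_{\lambda\in[0,1]}$ of $(\cK,S,\ve)$-morphisms $P\to P\otimes R$ such that
\begin{enumerate}[\upshape(1)]
\item $\Phi^0=\id\otimes1$;
\item $\|(\tau\otimes\tau_R)\circ\Phi^\lambda-\tau\|\le\ve$ for all $\tau\in T(P)$ and $\lambda\in[0,1]$;
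\item $(\Phi^1(a)-1/2)_+$ is full in $P\otimes R$ for all $a\in\cG$.
\end{enumerate}
\end{Lem}
\begin{proof}
Take $V$ as in the definition of flexibility, and put
\[J=\{f\in C([0,1],P\otimes V):f(0)\in\IC1\}.\]
Let $\chi\colon J\to\IC$ be evaluation at $0$, and define equivariant endomorphisms $r_t$ of $J$ by $(r_tf)(s)=f(ts)$.
Flexibility gives a unital equivariant $*$-homomorphism $h\colon P\to P\otimes J$ with $h(a)(0)=a\otimes1\otimes1$ and $h(a)(1)=1\otimes a\otimes1$.
We will construct a u.c.p.\ map $\Theta\colon J\to R$ and put
\[\Phi^\lambda=(\id\otimes(\Theta\circ r_\lambda))\circ h.\]
Then (1) holds, since $r_0=\chi(\cdot)1$.
Approximate $h(\cK)$ by finitely many sums of elementary tensors.
This gives a compact set $\cL\subset J$, invariant under all $r_t$, and $\eta>0$, such that every $\Phi^\lambda$ is a $(\cK,S,\ve)$-morphism as soon as $\Theta$ is an $(\cL,S,2\eta)$-morphism.

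Choose $\kappa>0$ with $\|r_tf-r_{t'}f\|\le\eta$ for $f\in\cL$ and $|t-t'|\le\kappa$.
Choose a finitely supported $w\colon\Gamma\to[0,1]$ with $w(1)=1$ and $|w(sg)-w(g)|\le\kappa$ for all $s\in S$, $g\in\Gamma$.
For example, let $w$ be $\max\{0,1-\kappa|g|\}$ on the subgroup generated by $S$, where $|g|$ is the word length, and zero elsewhere.
Put $K=\supp w\cup S\supp w$.

For $a\in\cG$, take a state $\omega_a$ of $P\otimes V$ with $\omega_a(a\otimes1)=\|a\|$.
Then
\[(\id\otimes(\omega_a\circ\ev_1))(h(a))=\|a\|1.\]
Represent $J$ faithfully and unitally on a separable Hilbert space, with infinite multiplicity, so that each $\omega_a\circ\ev_1$ is a vector state.
As $J$ is homotopy equivalent to $\IC$, it is quasidiagonal \cite{Voi}.
Hence there are finite rank projections that increase to $1$ and asymptotically commute with $J$ (Theorem 7.2.5 of \cite{BO}).
Compressing by one far enough along, we obtain a u.c.p.\ map $\varphi\colon J\to M_k$ and vector states $\omega_a'$ of $M_k$ such that $\varphi$ is multiplicative up to $\eta$ on $K^{-1}\cdot\cL$, and
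\begin{equation}\label{eq:see}
(\id\otimes(\omega_a'\circ\varphi))(h(a))\ge c1\quad\text{for all $a\in\cG$ and some $c>1/2$.}
\end{equation}

Take $\pi$ and $q$ from Lemma \ref{Lem:tower} for $K$, $k$ and $\delta=\ve/2$.
Let $E$ be the algebra of tuples $(f_g)_{g\in K}$ in $C([0,1],M_k)$ whose values at $0$ are all the same scalar.
It is the unitization of $\bigoplus_KC_0((0,1],M_k)$.
So the orthogonal maps $g\cdot\pi$ combine to a unital $*$-homomorphism $\Pi\colon E\to R$.
Define
\[\Theta(f)=\Pi\Bigl(\bigl[t\mapsto\varphi(r_{tw(g)}(g^{-1}\cdot f))\bigr]_{g\in K}\Bigr).\]
This map is u.c.p.\ and is multiplicative up to $\eta$ on $\cL$.

To check equivariance, put $\Lambda(f)(t)=\varphi(r_tf)-\chi(f)1$.
Then $\Lambda\colon J\to C_0((0,1],M_k)$ is linear, $\|\Lambda\|\le2$, $\Lambda\circ r_0=0$, and
\[\Theta(f)=\chi(f)1+\sum_{g\in\Gamma}g\cdot\pi\bigl(\Lambda(r_{w(g)}(g^{-1}\cdot f))\bigr).\]
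For $s\in S$ and $f\in\cL$, it follows that
\[\Theta(s\cdot f)-s\cdot\Theta(f)=\sum_{g\in K}g\cdot\pi\Bigl(\Lambda\bigl(g^{-1}s\cdot(r_{w(g)}f-r_{w(s^{-1}g)}f)\bigr)\Bigr).\]
The summands are orthogonal and have norm at most $2\eta$.
Thus $\Theta$ is an $(\cL,S,2\eta)$-morphism.

The element $(\id\otimes\ev_0)(\Phi^\lambda(a))-a\otimes1$ lies in $P\otimes qMq$ and has norm at most $2\|a\|$.
This gives (2).

Finally, suppose that $(\Phi^1(a)-1/2)_+$ lies in a proper closed ideal $I$ for some $a\in\cG$.
Let $e\in M_k$ be the rank one support of $\omega'_a$.
By Lemma \ref{Lem:tower}(2), there is a state $\Omega$ of $P\otimes R$ that vanishes on $I$ and satisfies $\Omega(1\otimes\pi(\tilde e))=1$.
In particular $\Omega(\Phi^1(a))\le1/2$.
The state $\Omega(1\otimes\Pi(\cdot))$ of $E$ must be the pure state $(f_g)_g\mapsto\omega_a'(f_1(1))$.
A state with a pure marginal is a product state, so $\Omega\circ(\id\otimes\Pi)$ is one.
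Since $w(1)=1$, we obtain
\[\Omega(\Phi^1(a))=\Omega\bigl((\id\otimes(\omega'_a\circ\varphi))(h(a))\otimes1\bigr)\ge c\]
from \eqref{eq:see}, a contradiction.
\end{proof}

\subsection{The inductive system}
Let $F$ be as in Theorem \ref{Thm:model}, and put
\[C:=F\star(\cO_2\otimes C(X_\Gamma)),\qquad A_n:=C\otimes R^{\otimes2n}.\]
By Lemmas \ref{Lem:join} and \ref{Lem:flip}, each $A_n$ is flexible, nuclear and amenable, and $\ev_0\colon C\to F$ is an equivalence.
Since $R$ has a unique tracial state, the tracial states of $A_n$ are exactly
\[\tau_n:=(\tau\circ\ev_0)\otimes\tau_R^{\otimes2n},\qquad\tau\in T(F).\]

Fix finite sets $S_n$ increasing to $\Gamma$.
For each $j$, fix a dense sequence $(a_{j,i})_i$ in $A_j$ that contains a dense subset of the positive cone.
For $g\ne1$, Lemma \ref{Lem:tower} gives a positive element $e_g\in R$ of norm one with $e_g(g\cdot e_g)=0$ and $\tau_R(e_g^2)>0$.
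For $n\ge1$, let $e_{g,n}$ be its copy in the last tensor factor of $A_n$.

We recursively choose compact sets $\cK_n\subset A_n$, finite sets $\cG_n\subset A_n$, and numbers $0<\ve_n\le\ve_{n-1}/2$.
We then apply Lemma \ref{Lem:key} to $(A_n,\cK_n,S_n,\ve_n,\cG_n)$ and put
\[\Phi_n^\lambda:=\Phi^\lambda(\cdot)\otimes1_R\colon A_n\to A_{n+1}.\]
For $y\in[0,1]^\IN$ and $m\ge n$, write $\Phi^y_{m,n}=\Phi_{m-1}^{y_{m-1}}\circ\dots\circ\Phi_n^{y_n}$.
A superscript $0$ or $1$ stands for the constant sequence.

At step $n$, let $\cL_n$ consist of the elements $\Phi^y_{n,j}(a_{j,i})$ with $y\in[0,1]^\IN$ and $i,j\le n$, together with the $e_{g,n}$ with $1\ne g\in S_n$.
This is a compact set determined by the earlier steps.
Let $\cG_n$ consist of those $\Phi^1_{n,j}(a_{j,i})$ and $e_{g,n}$ in this list that are positive of norm greater than $1/2$.
We require $\cK_n$ to contain $\cL_n$, $S_n\cdot\cL_n$, and $\Phi^\lambda_{n-1}(\cK_{n-1})$ for all $\lambda$.
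Adding up the errors, we see that whatever the later choices are,
\begin{equation}\label{eq:morph}
\Phi^y_{m,n}\text{ is a $(\cK_n,S_n,2\ve_n)$-morphism for all $m\ge n$ and all $y$.}
\end{equation}
By enlarging $\cK_n$ and decreasing $\ve_n$, we also arrange the following.
\begin{enumerate}[(a)]
\item For every $(\cK_n,S_n,2\ve_n)$-morphism $\Psi$ on $A_n$ and every $a\in\cG_{n-1}$, the element $(\Psi(\Phi^1_{n-1}(a))-1/2)_+$ is full.
\item Every state $\omega$ of $A_n$ with $|\omega(ab-ba)|\le4\ve_n$ for all $a,b\in\cK_n$ is within $2^{-n}$ of some tracial state, uniformly on $\cL_n$.
\item There is $\xi_n\in C_c(\Gamma,A_n)$ of norm at most one such that, for every $\Psi$ as in (a), the function $\Psi\circ\xi_n$ satisfies the three estimates in \eqref{eq:QAP} up to $2^{-n}$, for $g\in S_n$ and $a\in\Psi(\cL_n)$.
\end{enumerate}
For (a), write $1=\sum_ix_i^*(\Phi^1_{n-1}(a)-1/2)_+x_i$ and approximate $(t-1/2)_+$ by a polynomial; a sufficiently multiplicative map takes this sum to an invertible element of the same form.
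Condition (b) follows from compactness of the state space.
If $T(F)=\emptyset$, it means that no such $\omega$ exists.
For (c), first choose $\xi_n$ by \eqref{eq:QAP} for $A_n$, and then put its finitely many values and their adjoints in $\cK_n$.

Let $Y$ be a compact metrizable space and let $y\colon Y\to[0,1]^\IN$ be continuous.
Define u.c.p.\ maps
\begin{gather*}
\Phi^y_{\infty,n}\colon C(Y,A_n)\to\prod_mC(Y,A_m)\Big/\bigoplus_mC(Y,A_m),\\
f\mapsto\bigl(t\mapsto\Phi^{y(t)}_{m,n}(f(t))\bigr)_{m\ge n},
\end{gather*}
and let $\cA(y)$ be the closure of the increasing union of their images.
These maps are $C(Y)$-linear.
So \eqref{eq:morph} and the choice of $\cL_n$ show that $\cA(y)$ is a unital $\Gamma$-invariant \Cs-subalgebra.
It is the limit of a generalized inductive system of nuclear \Cs-algebras with c.p.c.\ connecting maps, hence nuclear by Proposition 5.1.3 of \cite{BK}.
It is amenable by (c).

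When $Y$ is a point and $y$ is the constant sequence $i\in\{0,1\}$, we write $A^i$ for $\cA(y)$.
Then $A^0=C\otimes R^{\otimes\infty}$.
We will show that $A^1\otimes\cZ$ has the properties stated in Theorem \ref{Thm:model}.

\subsection{Simplicity, traces and outerness}
\begin{Lem}\label{Lem:simple}
The algebra $A^1$ is simple.
\end{Lem}
\begin{proof}
Let $b\in A^1$ be positive of norm one.
Choose a positive $a_{j,i}$ such that $b'=\Phi^1_{\infty,j}(a_{j,i})$ satisfies $\|b-b'\|<1/2$.
For $n\ge i,j$, the element $\Phi^1_{n,j}(a_{j,i})$ has norm at least $\|b'\|>1/2$, so it lies in $\cG_n$.
By (a), applied to $\Psi=\Phi^1_{\infty,n+1}$, the element $(b'-1/2)_+$ is full.
It belongs to the closed ideal generated by $b$.
\end{proof}

For $\tau\in T(F)$ and $y\in[0,1]^\IN$, Lemma \ref{Lem:key}(2) shows that
\[\tau^y(\Phi^y_{\infty,n}(a)):=\lim_{m\to\infty}\tau_m(\Phi^y_{m,n}(a))\]
exists, uniformly in $\tau$ and $y$.
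This defines a tracial state $\tau^y$ of $\cA(y)$, and
\begin{equation}\label{eq:trace}
\|\tau^y\circ\Phi^y_{\infty,n}-\tau_n\|\le2\ve_n.
\end{equation}

\begin{Lem}\label{Lem:trace}
The map $\tau\mapsto\tau^1$ is an equivariant affine homeomorphism $T(F)\to T(A^1)$.
\end{Lem}
\begin{proof}
It is affine, equivariant and continuous by construction.
It is injective, by \eqref{eq:trace} applied to elements of $C\otimes1\subset A_n$.
Let $\sigma\in T(A^1)$.
By \eqref{eq:morph} and (b), there is $\tau^{(n)}\in T(F)$ such that $\sigma\circ\Phi^1_{\infty,n}$ is within $2^{-n}$ of $\tau^{(n)}_n$ on $\cL_n$.
With \eqref{eq:trace}, this shows that $(\tau^{(n)})^1$ converges to $\sigma$ at every $\Phi^1_{\infty,j}(a_{j,i})$.
The image of $T(F)$ is compact, so it contains $\sigma$.
\end{proof}

\begin{Lem}\label{Lem:outer}
The action on $A^1\otimes B$ is outer and strongly outer for every unital $\Gamma$-algebra $B$.
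\end{Lem}
\begin{proof}
Fix $g\neq1$, and put $b_n=\Phi^1_{\infty,n}(e_{g,n})\otimes1$.
The element $e_{g,n}$ commutes with the image of $\Phi^1_{n-1}$.
By \eqref{eq:morph}, $(b_n)$ is therefore a central sequence of positive contractions with $\|b_n(g\cdot b_n)\|\to0$.
For large $n$ we have $\|b_n\|>1/2$ by (a).
By \eqref{eq:trace} and Lemma \ref{Lem:trace}, $\sigma(b_n^2)\to\tau_R(e_g^2)>0$ for every tracial state $\sigma$.
If $g$ were inner, or inner in a tracial weak closure, then $g\cdot b_n-b_n$ would tend to zero in norm, or in the $2$-norm of that trace.
Then so would $b_n^2$, which is impossible.
\end{proof}

\subsection{The equivariant KK-class}
We need two facts about $\cA(y)$ for a continuous map $y\colon Y\to[0,1]^\IN$.
Let $Z\subset Y$ be closed, and put $U=Y\setminus Z$.

First, the restriction $\cA(y)\to\cA(y|_Z)$ is surjective with kernel $C_0(U)\cA(y)$.
Surjectivity follows from the Tietze theorem.
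For the kernel, suppose that $\Phi^y_{\infty,n}(f)$ has norm less than $\ve$ on $Z$.
Then for some $m$ we have $\|\Phi^{y(t)}_{m,n}(f(t))\|<\ve$ on $Z$, hence on a neighbourhood of $Z$.
Since the connecting maps are contractive, this persists for all larger $m$.

Second, let $i\in\{0,1\}$, and suppose that on each compact subset of $U$ all but finitely many coordinates of $y$ are identically $i$.
Then the kernel is canonically $C_0(U,A^i)$, because a generalized inductive limit does not depend on finitely many connecting maps.

\begin{Lem}\label{Lem:KK}
There is a unital invertible class $z_0\in\KK^\Gamma(A^1,A^0)$ with $\tau^0\circ(z_0)_*=\tau^1$ on $\K_0(A^1)$ for all $\tau\in T(F)$.
\end{Lem}
\begin{proof}
Let $\Delta=\{(\sigma,\rho):0\le\sigma\le\rho\le\infty\}$.
Define $y\colon\Delta\to[0,1]^\IN$ by letting the $n$th coordinate of $y(\sigma,\rho)$ be the length of $[n,n+1]\cap[\sigma,\rho]$.
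For $t\in[0,\infty]$, put
\[y^{(0)}(t)=y(0,t),\qquad y^{(1)}(t)=y(t,\infty)=1-y^{(0)}(t).\]
For $i\in\{0,1\}$, the map $\ev_\infty\colon\cA(y^{(i)})\to A^{1-i}$ is surjective with contractible kernel $C_0([0,\infty),A^i)$.
It is an equivalence by Lemma \ref{Lem:ext}.
So we have unital classes
\[z_i:=[\ev_0]\circ[\ev_\infty]^{-1}\in\KK^\Gamma(A^{1-i},A^i).\]

Now consider $\cA(y)$.
Its restriction to the side $\rho=\infty$ is $\cA(y^{(1)})$, and the kernel is $C_0(\{0\le\sigma\le\rho<\infty\},A^0)$, which is contractible.
By Lemma \ref{Lem:ext} again, $\ev_{(\infty,\infty)}\colon\cA(y)\to A^0$ is an equivalence.
Restricting to the sides $\sigma=0$ and $\rho=\infty$, we get
\[[\ev_{(0,0)}]=z_0\circ[\ev_{(0,\infty)}]=z_0\circ z_1\circ[\ev_{(\infty,\infty)}].\]
On the side $\sigma=\rho$ the map $y$ is constantly $0$, so $[\ev_{(0,0)}]=[\ev_{(\infty,\infty)}]$.
Hence $z_0\circ z_1=1$.
The same argument with $1-y$ in place of $y$ gives $z_1\circ z_0=1$.

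Let $p$ be a projection in a matrix algebra over $\cA(y^{(0)})$.
The function $t\mapsto\tau^{y^{(0)}(t)}(p(t))$ is continuous on $[0,\infty]$, by the uniform convergence in the definition of $\tau^y$.
On $[0,\infty)$ it is the value of $\tau^0$ on a continuous path of projections over $A^0$, so it is constant.
Thus $\tau^0(p(0))=\tau^1(p(\infty))$, which proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:model}]
The inclusions $A_n\to A_{n+1}$ are equivalences, and $\tau_R$ gives equivariant conditional expectations $A^0\to A_n$.
Hence $A^0$ is the homotopy colimit of the $A_n$ in $\KK^\Gamma$ (Proposition 2.6 and Lemma 2.7 of \cite{MN}), and $C\to A^0$ is an equivalence.
Put $A=A^1\otimes\cZ$.
It is standard by (c) and Lemmas \ref{Lem:simple} and \ref{Lem:outer}.
The chain
\[A\longleftarrow A^1\xrightarrow{\ z_0\ }A^0\longleftarrow C\longrightarrow F\]
consists of unital invertible classes that respect the pairings with $T(F)$.
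Together with Lemma \ref{Lem:trace}, this proves the theorem.
\end{proof}

\begin{Rem}\label{Rem:E}
Amenability was used only to obtain $X_\Gamma$, condition (c), and Lemma \ref{Lem:ext}.
In equivariant E-theory \cite{GHT}, every surjection with contractible kernel is invertible.
So the same proof with $C=F\star\cO_2$ applies to an arbitrary action of an arbitrary countable group on a unital separable nuclear \Cs-algebra $F$.
It gives the conclusion of Theorem \ref{Thm:model} without amenability of $A$, and with $\mathrm E^\Gamma$ in place of $\KK^\Gamma$.
\end{Rem}

\section{Proof of Theorem \ref{Thm:range}}
We use the following existence and uniqueness theorem of Gabe and Szab\'o (Theorem E of \cite{GS}).
Let $D$ and $E$ be Kirchberg algebras with amenable outer actions, and let $\IK$ now carry the trivial action.
A \emph{proper cocycle embedding} $(\psi,u)\colon D\to E\otimes\IK$ consists of an injective $*$-homomorphism $\psi$ and a cocycle $u$ of unitaries in $1+E\otimes\IK$ with $\psi(g\cdot d)=u_g(g\cdot\psi(d))u_g^*$.
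Such pairs, injective or not, have functorial and homotopy invariant $\KK^\Gamma$-classes.
Being \emph{anchored} is a condition on $u$ alone, and it holds for $u=1$.

The theorem states that every class in $\KK^\Gamma(D,E)$ is represented by an anchored proper cocycle embedding.
Moreover, if two of these, $(\psi,u)$ and $(\psi',u')$, have the same class, then there is a continuous path $(w_t)_{t\ge0}$ of unitaries in $1+E\otimes\IK$ with $w_0=1$ and
\[w_t\psi(d)w_t^*\to\psi'(d),\qquad w_tu_g(g\cdot w_t^*)\to u'_g\qquad(d\in D,\ g\in\Gamma).\]

\begin{proof}[Proof of Theorem \ref{Thm:range}]
The space $X_\Gamma$ is equivariantly contractible for every finite subgroup of $\Gamma$.
As $\Gamma$ has the Haagerup property, $\IC\to C(X_\Gamma)$ is an equivalence by \cite{HK} and Theorem 8.5 of \cite{MN}.
Applying the construction of Section 3 to $C(X_\Gamma)\otimes\cO_\infty$, we get a standard Kirchberg algebra $N$ such that $\IC\to N$ is an equivalence.
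By Theorem \ref{Thm:model}, we may replace $F$ and $D\otimes N$ by standard algebras.
Tensoring the latter with $N$ once more, we may assume that $D$ is a Kirchberg algebra with a unital equivariant embedding $j_D\colon N\to D$.
Put $E=F\otimes N$, and let $j_E\colon N\to E$ be the second factor embedding.
The actions on $D$ and $E$ are amenable, and outer by Lemma \ref{Lem:outer}.

Identify $x$ with a class in $\KK^\Gamma(D,E)$ through the equivalence $F\to E$, and represent it by an anchored proper cocycle embedding $(\psi,u)$.
Since $x$ is unital and $\IC\to N$ is an equivalence, $x\circ[j_D]=[j_E]$.
Let $e\in\IK$ be a rank one projection.
The uniqueness statement, applied to $(\psi\circ j_D,u)$ and $(j_E\otimes e,1)$, gives a path $(w_t)$ with $w_0=1$ such that
\[w_t\psi(1)w_t^*\to1\otimes e,\qquad w_t^*(g\cdot w_t)\to u_g.\]
In particular, the maps $\psi_t=\Ad(w_t)\circ\psi$ are asymptotically equivariant.
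Hence
\[F':=\Bigl\{(a,f,d)\in F\oplus C_b([0,\infty),E)\oplus D:\ f(0)=a\otimes1,\ \lim_{t\to\infty}\|f(t)\otimes e-\psi_t(d)\|=0\Bigr\}\]
is a unital $\Gamma$-algebra.
It is an extension of $F\oplus D$ by $C_0((0,\infty),E)$, so it is nuclear and amenable.
Let $q_F$ and $q_D$ be the two quotient maps.

As $D$ and $E$ have no traces, $q_F$ identifies $T(F)$ with $T(F')$.
The kernel of $q_D$ is the mapping cone of the equivalence $F\to E$, so $q_D$ is an equivalence by Lemma \ref{Lem:ext}.
The maps $(a,f,d)\mapsto w_t^*(f(t)\otimes e)w_t$, with the cocycles $w_t^*(g\cdot w_t)$, extend continuously to $t=\infty$ with limit $(\psi\circ q_D,u)$.
This homotopy shows that $[q_F]=x\circ[q_D]$.
Now apply Theorem \ref{Thm:model} to $F'$.
\end{proof}

\section{Proof of Theorem \ref{Thm:AF}}
In this section $\Gamma=\IF_n$, with free generators $s_1,\dots,s_n$.
For a $\IZ\Gamma$-module $L$, the homology groups $H_1(L)$ and $H_0(L)$ are the kernel and cokernel of
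\[L^n\to L,\qquad(m_i)_i\mapsto\sum_i(s_i-1)m_i.\]
If $\Gamma$ acts on an AF-algebra $A$, then $A\rtimes_{\mathrm r}\Gamma$ satisfies the UCT by \cite{HK}.
The Pimsner--Voiculescu sequence \cite{PV} gives
\begin{equation}\label{eq:PV}
\K_j(A\rtimes_{\mathrm r}\Gamma)\cong H_j(\K_0(A))\qquad(j=0,1),
\end{equation}
where the unit corresponds to the class of $[1_A]$.

The implication (2)$\Rightarrow$(1) is trivial.
For (1)$\Rightarrow$(3), note that $L=\K_0(A)$ is torsion-free and that $u=[1_A]$ is non-zero and invariant.
Put $U=\{r\in\IQ:ru\in L\}$, and define
\[\epsilon(r)=[ru],\qquad v((r_i)_i)=(r_iu)_i,\qquad\theta((m_i)_i)=([m_i])_i.\]
As $L/Uu$ is torsion-free, these maps satisfy (3).
The last sentence of the theorem follows by taking $U=\IZ$ and letting $v$ be the inclusion of a direct summand.

It remains to prove (3)$\Rightarrow$(2).
Write $\LC(X)$ for the locally constant $\IQ$-valued functions on a space $X$.
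The next lemma uses the bounded flows of Block and Weinberger \cite{BW}.

\begin{Lem}\label{Lem:flow}
There is a totally disconnected compact metrizable amenable $\Gamma$-space $X$ with $H_0(\LC(X))=0$.
\end{Lem}
\begin{proof}
Let $f\colon\Gamma\to\IZ$ be bounded.
Root the Cayley tree at the identity.
Working outwards, at each vertex $g$ add $f(g)$ to the incoming flow, and divide the sum among the outgoing edges into integers that are as equal as possible.
There are at least three outgoing edges, so all values are bounded by $\|f\|_\infty$.
Thus $f$ is the divergence of a bounded integer flow.
It follows that every function $f\colon\Gamma\to\IQ$ with finite range has the form $\sum_i(s_i-1)f_i$, where the $f_i$ also have finite range.

Embed $\LC(\partial\Gamma)$ in $\ell^\infty(\Gamma)$ through an orbit map.
Adjoining such $f_i$ repeatedly, we enlarge it to a countable invariant $\IQ$-algebra of functions with finite range and with $H_0=0$.
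This algebra is $\LC(X)$ for its spectrum $X$.
The space $X$ is amenable because it maps equivariantly to $\partial\Gamma$.
\end{proof}

\begin{Lem}\label{Lem:module}
Assume {\upshape(3)}, and let $X$ be as above.
There are a countable $\IZ\Gamma$-module $L$ that is torsion-free as a group, an invariant element $u\in L$, and an equivariant surjection $\phi\colon L\to\LC(X)$ with $\phi(u)=1$, such that
\[(H_0(L),[u],H_1(L))\cong(\K_0(B),[1_B],\K_1(B)).\]
\end{Lem}
\begin{proof}
Let $\Omega$ be the $\IZ\Gamma$-module with generators $e_1,\dots,e_n$ and the single relation $\sum_i(s_i-1)e_i=0$.
The defining map $\IZ\Gamma\to\IZ\Gamma^n$ is injective, also modulo every prime, so $\Omega$ is torsion-free.
For an abelian group $W$, the exact sequence
\[0\to\IZ\Gamma\otimes W\to\IZ\Gamma^n\otimes W\to\Omega\otimes W\to0\]
gives $H_0(\Omega\otimes W)=W^n$ and $H_1(\Omega\otimes W)=W$.
Here $w\in W$ corresponds to the cycle $(e_i\otimes w)_i$.

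Put $G_j=\K_j(B)$.
Let $L_0$ be the pushout of
\[U\longleftarrow\Omega\otimes U^n\xrightarrow{\ \id\otimes v\ }\Omega\otimes G_1,\]
where $U$ is a trivial module and the left map sends $e_i\otimes(r_1,\dots,r_n)$ to $r_i$.
Let $u$ be the image of $1\in U$.
The module $L_0$ is an extension of $\Omega\otimes\operatorname{coker}v$ by $U$, so it is torsion-free.
The left map is an isomorphism on $H_1$, and the right map is injective on $H_0$.
The Mayer--Vietoris sequence therefore gives $H_1(L_0)=G_1$, and identifies $H_0(L_0)$ with the pushout of $U\leftarrow(U^n)^n\to G_1^n$.
This group is an extension of $(\operatorname{coker}v)^n$ by $U$, so it is torsion-free.
The elements of $U$ and the $e_i\otimes w$ provide an additive section $H_0(L_0)\to L_0$.

Since $\theta\circ v=\epsilon^{\oplus n}$, the maps $\epsilon$ and $(w_i)_i\mapsto\sum_i\theta_i(w_i)$ define a homomorphism $H_0(L_0)\to G_0$ with $[u]\mapsto[1_B]$.
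Extend $U\subset\IQ$ to a homomorphism $H_0(L_0)\to\IQ$.
This gives an equivariant map $\phi\colon L_0\to\LC(X)$ with values in the constants and with $\phi(u)=1$.

Let $Y=\IZ^{\oplus\IN}\oplus\LC(X)$ as an abelian group, and put $L_1=L_0\oplus(\IZ\Gamma\otimes Y)$.
Extend $\phi$ equivariantly by $\phi(1\otimes(m,f))=f$; it is now surjective.
We have $H_1(L_1)=G_1$ and $H_0(L_1)=H_0(L_0)\oplus Y$.
Use the summand $\IZ^{\oplus\IN}$ to extend the map $H_0(L_0)\to G_0$ to a surjection $H_0(L_1)\to G_0$.
Its kernel $W_1$ is torsion-free and has an additive lift $j_1\colon W_1\to L_1$.

Suppose that we are given a torsion-free module $L_k$, a torsion-free subgroup $W_k\subset H_0(L_k)$ with quotient $G_0$, and an additive lift $j_k\colon W_k\to L_k$.
Let $L_{k+1}$ be the quotient of $L_k\oplus(\IZ\Gamma^n\otimes W_k)$ by the module relations
\[j_k(w)=\sum_i(s_i-1)e_i\otimes w\qquad(w\in W_k).\]
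It is an extension of $\Omega\otimes W_k$ by $L_k$, hence torsion-free.
The Mayer--Vietoris sequence gives
\[H_1(L_{k+1})=H_1(L_k),\qquad H_0(L_{k+1})=G_0\oplus W_k^n.\]
Put $W_{k+1}=W_k^n$, and lift it by the new generators $e_i\otimes w$.
By Lemma \ref{Lem:flow}, there are $\IQ$-linear maps $\Lambda_i\colon\LC(X)\to\LC(X)$ with $\sum_i(s_i-1)\Lambda_i=\id$.
So $\phi$ extends to $L_{k+1}$ by $\phi(e_i\otimes w)=\Lambda_i(\phi(j_k(w)))$.

Each $W_k$ dies in $H_0(L_{k+1})$, and homology commutes with increasing unions.
Thus $L=\bigcup_kL_k$ has the required properties.
\end{proof}

\begin{proof}[Proof of {\upshape(3)$\Rightarrow$(2)}]
Take $X$, $L$, $u$, $\phi$ as above, and put $F=C(X)\otimes\cQ$.
Let $D$ be a unital Kirchberg algebra satisfying the UCT with
\[(\K_0(D),[1_D],\K_1(D))=(L,u,0).\]
By the Kirchberg--Phillips theorem, the generators $s_i$ lift to automorphisms of $D$, which define an action of $\Gamma$.
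By the UCT, $\phi$ is an invariant element of $\KK(D,F)=\mathrm{Hom}(L,\LC(X))$.

Since $\Gamma$ has the Haagerup property, $\KK^\Gamma$ agrees with the representable theory $\mathrm{RKK}^\Gamma$ over the Cayley tree (\cite{HK} and Theorem 7.1 of \cite{MN}).
Decomposing the tree into vertices and edges gives, for every $\Gamma$-algebra $P$, an exact sequence
\[\KK_1(P,F)^n\to\KK^\Gamma(P,F)\to\KK(P,F)\xrightarrow{(s_i-1)_i}\KK(P,F)^n.\]
For $P=D$, it shows that $\phi$ lifts to some $x\in\KK^\Gamma(D,F)$.
For $P=\IC$, it shows that $x$ is unital, because $\phi(u)=1$ and $\K_1(F)=0$.

Theorem \ref{Thm:range} now gives a standard $\Gamma$-algebra $A$ satisfying the UCT, with $(\K_0(A),[1_A])\cong(L,u)$ as pointed modules, $\K_1(A)=0$, $T(A)=\Prob(X)$, and pairing $\phi$.
The image of $\phi$ is dense in $C(X,\mathbb R)$, so $A$ is AF by Section \ref{sub:AF}.
By Section \ref{sub:ame} and \eqref{eq:PV}, $A\rtimes_{\mathrm r}\Gamma$ is a unital Kirchberg algebra satisfying the UCT, with the same pointed K-theory as $B$.
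It is therefore isomorphic to $B$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AD} C.~Anantharaman-Delaroche, \emph{Syst\`emes dynamiques non commutatifs et moyennabilit\'e}. Math. Ann. 279 (1987), 297--315.
\bibitem{Arv} W.~Arveson, \emph{Notes on extensions of \Cs-algebras}. Duke Math. J. 44 (1977), 329--355.
\bibitem{BK} B.~Blackadar, E.~Kirchberg, \emph{Generalized inductive limits of finite-dimensional \Cs-algebras}. Math. Ann. 307 (1997), 343--380.
\bibitem{BW} J.~Block, S.~Weinberger, \emph{Aperiodic tilings, positive scalar curvature, and amenability of spaces}. J. Amer. Math. Soc. 5 (1992), 907--918.
\bibitem{BO} N.~P.~Brown, N.~Ozawa, \emph{\Cs-algebras and finite-dimensional approximations}. Grad. Stud. Math. 88, Amer. Math. Soc., 2008.
\bibitem{CGS} J.~Carri\'on, J.~Gabe, C.~Schafhauser, A.~Tikuisis, S.~White, \emph{Classifying $*$-homomorphisms I: unital simple nuclear \Cs-algebras}. arXiv:2307.06480.
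\bibitem{Dad94} M.~Dadarlat, \emph{Shape theory and asymptotic morphisms for \Cs-algebras}. Duke Math. J. 73 (1994), 687--711.
\bibitem{Dad03} M.~Dadarlat, \emph{Some remarks on the universal coefficient theorem in KK-theory}. Math. Scand. 93 (2003), 73--90.
\bibitem{EHS} E.~G.~Effros, D.~E.~Handelman, C.-L.~Shen, \emph{Dimension groups and their affine representations}. Amer. J. Math. 102 (1980), 385--407.
\bibitem{FSZ} J.~Frisch, B.~Seward, A.~Zucker, \emph{Minimal subdynamics and minimal flows without characteristic measures}. Forum Math. Sigma 12 (2024).
\bibitem{GS} J.~Gabe, G.~Szab\'o, \emph{The dynamical Kirchberg--Phillips theorem}. Acta Math. 232 (2024), 1--77; arXiv:2205.04933.
\bibitem{Gar} E.~Gardella, \emph{A classification theorem for amenable, strongly outer actions}. arXiv:2612.11494.
\bibitem{Goo} K.~R.~Goodearl, \emph{Notes on a class of simple \Cs-algebras with real rank zero}. Publ. Mat. 36 (1992), 637--654.
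\bibitem{GHT} E.~Guentner, N.~Higson, J.~Trout, \emph{Equivariant E-theory for \Cs-algebras}. Mem. Amer. Math. Soc. 148 (2000), no.~703.
\bibitem{HK} N.~Higson, G.~Kasparov, \emph{E-theory and KK-theory for groups which act properly and isometrically on Hilbert space}. Invent. Math. 144 (2001), 23--74.
\bibitem{JS} X.~Jiang, H.~Su, \emph{On a simple unital projectionless \Cs-algebra}. Amer. J. Math. 121 (1999), 359--413.
\bibitem{Kas} G.~Kasparov, \emph{Equivariant KK-theory and the Novikov conjecture}. Invent. Math. 91 (1988), 147--201.
\bibitem{Kis} A.~Kishimoto, \emph{Outer automorphisms and reduced crossed products of simple \Cs-algebras}. Comm. Math. Phys. 81 (1981), 429--435.
\bibitem{MN} R.~Meyer, R.~Nest, \emph{The Baum--Connes conjecture via localisation of categories}. Topology 45 (2006), 209--259.
\bibitem{OS} N.~Ozawa, Y.~Suzuki, \emph{On characterizations of amenable \Cs-dynamical systems and new examples}. Selecta Math. (N.S.) 27 (2021), Paper No.~92.
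\bibitem{Phi} N.~C.~Phillips, \emph{A classification theorem for nuclear purely infinite simple \Cs-algebras}. Doc. Math. 5 (2000), 49--114.
\bibitem{Pim} M.~Pimsner, \emph{A class of \Cs-algebras generalizing both Cuntz--Krieger algebras and crossed products by $\IZ$}. Fields Inst. Commun. 12 (1997), 189--212.
\bibitem{PV} M.~Pimsner, D.~Voiculescu, \emph{K-groups of reduced crossed products by free groups}. J. Operator Theory 8 (1982), 131--156.
\bibitem{Ror} M.~R{\o}rdam, \emph{The stable and the real rank of $\cZ$-absorbing \Cs-algebras}. Internat. J. Math. 15 (2004), 1065--1084.
\bibitem{SWW} Y.~Sato, S.~White, W.~Winter, \emph{Nuclear dimension and $\cZ$-stability}. Invent. Math. 202 (2015), 893--921.
\bibitem{Spi} J.~Spielberg, \emph{Free-product groups, Cuntz--Krieger algebras, and covariant maps}. Internat. J. Math. 2 (1991), 457--476.
\bibitem{Suzeq} Y.~Suzuki, \emph{Simple equivariant \Cs-algebras whose full and reduced crossed products coincide}. J. Noncommut. Geom. 13 (2019), 1577--1585.
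\bibitem{Suzsf} Y.~Suzuki, \emph{Every countable group admits amenable actions on stably finite simple \Cs-algebras}. arXiv:2204.04480.
\bibitem{Suz} Y.~Suzuki, \emph{Free groups amenably act on unital simple AF-algebras}. arXiv:2610.01460.
\bibitem{Voi} D.~Voiculescu, \emph{A note on quasi-diagonal \Cs-algebras and homotopy}. Duke Math. J. 62 (1991), 267--271.
\end{thebibliography}
\end{document}
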